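\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\title[Heegaard splittings with stable genus $p+q-1$]{Heegaard splittings of genera $p$ and $q$\\ with stable genus $p+q-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\begin{abstract}
Takao found reducible $3$-manifolds with two Heegaard surfaces of genus $2k$ whose smallest common stabilization has genus $3k$.
For all $p\geq q\geq 2$ with $p\geq 3$, we construct a closed hyperbolic $3$-manifold with Heegaard surfaces of genera $p$ and $q$ whose smallest common stabilization has genus exactly $p+q-1$.
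Isotopies are allowed to exchange the handlebodies.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected, orientable $3$-manifold.
A {\it Heegaard splitting} $(\Sigma ,H^-,H^+)$ of $M$ is a decomposition into two handlebodies with common boundary $\Sigma $, and its {\it genus} is that of $\Sigma $.
We call two splittings {\it isotopic} when their surfaces are isotopic, whether or not the order of the handlebodies is respected.
Adding trivial handles to $\Sigma $ produces a {\it stabilization}.
By Reidemeister \cite{reidemeister} and Singer \cite{singer}, two splittings of $M$ always have isotopic stabilizations.
The least genus at which this happens is their {\it stable genus}.

The Stabilization Conjecture predicted that splittings of genera $p\geq q$ have stable genus at most $p+1$.
Counterexamples in closed manifolds were given by Bachman \cite{bachman}, with genera $g,g$ and stable genus at least $\frac32g-3$, and by Johnson \cite{johnson2}, with genera $2k,2k-1$ and stable genus $3k-1$.
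Takao \cite{takao} used connected sums to obtain genera $2k,2k$ and stable genus $3k$.
To our knowledge this value, $p+\frac12q$, has remained the largest known for closed manifolds, and it is attained only for $p=q$ even.
We raise it as follows.

\begin{Thm}\label{main}
For all integers $p\geq q\geq 2$ with $p\geq 3$, there is a closed, orientable, hyperbolic $3$-manifold with Heegaard splittings of genera $p$ and $q$ whose stable genus is $p+q-1$.
\end{Thm}

Thus two Heegaard surfaces of genus $g\geq 3$ can have stable genus $2g-1$.
In the case treated by Takao, $3k$ is replaced by $4k-1$.
The theorem also gives a counterexample to the conjecture in genus three, and shows that $q-1$ stabilizations of the larger splitting may be needed however large $p$ is.

There is also an oriented version of the problem, in which isotopies must respect the order of the handlebodies.
For that version Hass, Thompson and Thurston \cite{hass} obtained stable genus $2g$ by comparing a genus $g$ splitting with its reverse; see also \cite{johnson1}.
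Their two splittings have the same surface, so they are isotopic in our sense.
For manifolds with torus boundary, where the boundary distinguishes the two sides, Bachman \cite{bachman} obtained the lower bound $2g-4$.
In the other direction, Rubinstein and Scharlemann \cite{rubinstein} gave a linear upper bound for non-Haken manifolds, and a preprint of Johnson \cite{johnson3} gives the general upper bound $\frac32p+2q-1$.
Theorem \ref{main} does not determine the largest possible stable genus.
We have not been able to decide whether $p+q$ occurs in the unoriented version, or whether $p+q$ is always an upper bound.

Our manifold contains a rectangular array of long product regions whose cross sections are one-holed tori.
One splitting sweeps the array column by column, and the other row by row.
A common stabilization yields a two-parameter family of surfaces of bounded area, each of which labels the vertices of a planar graph with signs.
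A cup product computation shows that the signs can be separated by deleting at most as many vertices as the genus.
A winding number argument then finds a labeling which needs $p+q-1$ vertices.

The use of harmonic maps and long product regions is taken from \cite{hass}.
Our signs play the role of ``mostly above'' and ``mostly below'' in \cite{johnson2,takao}, and the four kinds of paths in Section \ref{Paths} resemble the four labels of \cite{rubinstein}.
Two ideas come from graph theory: measuring a cut by the rank of a matrix \cite{oum}, and bounding the width of a grid by crossing paths \cite{seymour}.

\section{Heegaard splittings}\label{Splittings}

Fix $p$ and $q$ as in Theorem \ref{main}.
Let $\Gamma $ be the plane graph whose vertices are the integer points $(i,j)$ of the rectangle $R=[1,2q]\times [1,2p]$ with $i+j$ even.
Two vertices are joined by a segment when both coordinates differ by one.
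A {\it site} is a pair $v=(a,b)$ of integers with $1\leq a\leq q$ and $1\leq b\leq p$.
It has two vertices
$$s_v=s_{a,b}=(2a-1,2b-1),\qquad e_v=e_{a,b}=(2a,2b).$$
The edges are the {\it bars} $s_{a,b}e_{a,b}$, the {\it row edges} $e_{a,b}s_{a+1,b}$, the {\it column edges} $e_{a,b}s_{a,b+1}$ and the {\it twist edges} $e_{a,b}s_{a+1,b+1}$; see Figure \ref{grid}.
The vertices $s_{1,1}$ and $e_{q,p}$ are the {\it leaves}.
We call $(1,1)$ and $(q,p)$ the {\it corner} sites and the others {\it ordinary}.
The graph is preserved by the half-turn of $R$, and exchanging the coordinates exchanges the roles of $p$ and $q$.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.65]
\foreach \a in {1,2,3,4}{\foreach \b in {1,2,3,4}{
 \draw[line width=2pt] (2*\a-1,2*\b-1)--(2*\a,2*\b);
 \fill (2*\a-1,2*\b-1) circle (3.5pt);
 \fill (2*\a,2*\b) circle (3.5pt);}}
\foreach \a in {1,2,3}{\foreach \b in {1,2,3,4}{
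 \draw (2*\a,2*\b)--(2*\a+1,2*\b-1);
 \draw (2*\b,2*\a)--(2*\b-1,2*\a+1);}}
\foreach \a in {1,2,3}{\foreach \b in {1,2,3}{
 \draw[dashed] (2*\a,2*\b)--(2*\a+1,2*\b+1);}}
\node[left] at (1,1) {$s_{1,1}$};
\node[left] at (1.9,2) {$e_{1,1}$};
\node[left] at (1,3) {$s_{1,2}$};
\node[right] at (8,8) {$e_{q,p}$};
\end{tikzpicture}
\caption{The graph $\Gamma $ for $p=q=4$. Bars are thick and twist edges are dashed.}
\label{grid}
\end{figure}

We now draw a link.
For a small $\varepsilon >0$, consider the two families of lines
$$x=k-(-1)^k\varepsilon y\quad (0\leq k\leq 2q),\qquad y=k-(-1)^k\varepsilon x\quad (0\leq k\leq 2p).$$
The {\it cell} of a vertex $u=(i,j)$ is the quadrilateral between the lines $i-1,i$ of the first family and the lines $j-1,j$ of the second.
If $u$ is not a leaf, let $L_u$ be the boundary of a very small neighborhood of its cell.
Two of these curves meet exactly when their vertices are adjacent, and then they bound a small lens.
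Choose the crossings so that the diagram is alternating.
Every lens becomes a clasp, and we obtain a chainmail link $L^0\subset S^3$ in the sense of Polyak (see \cite{agol}).

The function $x$ has one minimum and one maximum on each component.
They lie at the two upper corners of the cell for $L_{s_v}$, and at the two lower corners for $L_{e_v}$.
Hence the clasp of a bar or row edge hooks a maximum of $x$ to a minimum, while both strands at any other clasp are monotone in $x$.
Different clasps occupy disjoint ranges of $x$, and the bars occur in the lexicographic order of $(a,b)$.
The same statements hold for $y$, with rows and columns exchanged.

Add to $L^0$ some circles called {\it belts}, each bounding a disk perpendicular to the plane and punctured twice by $L^0$.
For each twist edge there is a belt whose disk cuts across the lens and meets each of the two components once.
For each ordinary site $v$ there is a belt whose disk meets the two strands of $L_{s_v}$ just before the clasp of the bar.
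Let $X_1$ be the exterior of the resulting link.

The belt of $v$ bounds a second disk beyond the clasp, punctured twice by $L_{e_v}$.
These two disks cut off a piece $Q$ of $X_1$, the exterior of a clasp in $D^2\times [0,1]$.
We call any copy of $Q$ a {\it block}, and write $X_0$ for the rest of $X_1$.
A block is a product $P\times [0,1]$, where $P$ is a one-holed torus.
Each end $P\times \{0\}$, $P\times \{1\}$ consists of a twice-punctured disk and the tube around the hook which ends on that disk.
Indeed, the bridge disks of the two hooks meet the middle level in arcs which cross once, so they define a canceling pair of handles.

For an integer $n\geq 1$, replace each block of $X_1$ by a {\it stack} of $3n$ blocks placed end to end, and call the result $X$.
This is again a link exterior: a chain of unknots has been inserted in the bar of each ordinary site.
Write $\mu ,\lambda $ for the meridian and longitude of a component.
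Let $M$ be the Dehn filling of $X$ along the following slopes, where $N$ and $N_\tau $ are positive integers and $\ell $ is a prime:
\begin{itemize}
\item $\mu +N_\tau \lambda $ on the belt of a twist edge $\tau $, and $\mu +N\lambda $ on the other belts;
\item $\mu +\ell \lambda $ on the two {\it corner components} $L_{e_{1,1}}$ and $L_{s_{q,p}}$;
\item $\lambda +N\mu $ on all remaining components.
\end{itemize}
Let $V^-$ and $V^+$ be the solid tori attached at $L_{e_{1,1}}$ and $L_{s_{q,p}}$, respectively.
In every other attached solid torus the {\it level slope}, meaning $\lambda $ for a belt and $\mu $ otherwise, is a longitude.

For an ordinary site $v$, let $W_v$ be the union of its stack and the solid tori attached at its belt, at its chain, and at $L_{s_v}$ and $L_{e_v}$.
These solid tori meet the blocks in longitudinal annuli.
Therefore $W_v\cong P\times [0,1]$, and the blocks are, up to collars, successive subproducts.

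Let $E$ be the closure of the complement of $V^\pm $ and all the $W_v$ in $M$.
Filling the belt of a twist edge only inserts full twists in its two strands, so $E$ embeds in $S^3$.
Let $L=\bigcup L_u$ be the link obtained from $L^0$ by inserting these twists and undoing the clasp of every bar.
Then $E$ is the exterior of the union of $L$ and one short arc from $L_{s_v}$ to $L_{e_v}$ for each ordinary $v$.
The two ends of $W_v$ are the punctured tori around $L_{s_v}$ and $L_{e_v}$, and $\partial P\times [0,1]$ is the annulus around the arc.
The linking number $\lk (L_u,L_w)$ is $\pm 1$ for a row or column edge $uw$, is $\pm N_\tau \pm 1$ for a twist edge $\tau =uw$, and is zero otherwise.

Regard half-spaces as balls by intersecting them with a large cube, and put $t_0=1+\frac32\varepsilon $.
Define
$$H^-_A=(X_0\cap \{x\leq t_0\})\cup V^-,\qquad H^-_B=(X_0\cap \{y\leq t_0\})\cup V^-.$$

\begin{Prop}\label{splittings}
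The submanifolds $H^-_A$ and $H^-_B$ are handlebodies of Heegaard splittings $A=(\Sigma _A,H^-_A,H^+_A)$ and $B=(\Sigma _B,H^-_B,H^+_B)$ of $M$, of genera $p$ and $q$.
\end{Prop}

\begin{proof}
The ball $\{x\leq t_0\}$ meets the link in $p$ trivial arcs, belonging to $L_{e_{1,1}}$ and $L_{s_{1,2}},\ldots ,L_{s_{1,p}}$.
Their exterior is a genus $p$ handlebody, and $V^-$ is attached to it along a primitive annulus.
So $H^-_A$ is a genus $p$ handlebody.

Enlarge it by moving the plane $x=t_0$ to the right, adding each $W_v$ and the solid torus of each twist edge as the plane passes them.
A slab containing no bar, row edge or belt contributes the exterior of a braid.
The clasp of a row edge contributes a copy of $Q$, and a bar contributes $W_v$, each attached along $P\times \{0\}$.
The belt of a twist edge can be placed in a level plane, and its solid torus is then attached along a longitudinal annulus.
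Every step adds a collar, so the isotopy class of the submanifold does not change.
Stop just before the maximum of $L_{s_{q,p}}$.
By the half-turn symmetry, what remains is the exterior of $p$ trivial arcs in a ball together with $V^+$, which is a handlebody.
The proof for $B$ is the same with $y$ in place of $x$.
\end{proof}

The isotopy in this proof, preceded and followed by retractions of the handlebodies to spines, is a {\it sweep-out} $\sigma ^A_t:\Sigma _A\rightarrow M$, $t\in [0,1]$.
For $0<t<1$ the map $\sigma ^A_t$ is an embedding bounding a handlebody $M^A_t$, and these handlebodies increase with $t$.
We take the two spines to contain the cores of $V^-$ and $V^+$.
Define $\sigma ^B_t$ and $M^B_t$ in the same way.

The next argument is similar to one in \cite[Section 1]{johnson3}.

\begin{Prop}\label{upper}
The stable genus of $A$ and $B$ is at most $p+q-1$.
\end{Prop}

\begin{proof}
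Put $H=H^-_A\cup H^-_B$.
This is the union of $V^-$ and the exterior of $p+q-1$ trivial arcs in the ball $\{x\leq t_0\text{ or }y\leq t_0\}$.
It is a regular neighborhood of the union of $H^-_A$ and the following graph.
Take a segment of the line $y=-1$ starting in $H^-_A$.
For $a=2,\ldots ,q$, attach to it, within the plane $x=2a-\frac32$, a meridian of the lower side of $L_{s_{a,1}}$.
The segment is transverse to the surfaces $\sigma ^A_t$, and the $q-1$ loops lie in distinct ones.
The first loop is parallel to $\Sigma _A$ along a vertical annulus, so it forms a trivial handle with its stem.
Shrink this handle into a small ball, and repeat with the following loops.
This shows that $\partial H$ is a stabilization of $\Sigma _A$ of genus $p+q-1$.
By symmetry it is also a stabilization of $\Sigma _B$.
\end{proof}

\section{Sweep-outs of bounded area}\label{Area}

We use the following theorem of Adams \cite[Theorem 2.1]{adams2}.
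Take a reduced alternating diagram of a prime, non-split link which is not a $2$-braid.
Add unknots perpendicular to the plane, each meeting it in two regions which share no edge.
Suppose that no pair of regions is used twice, and that the unknots project to disjoint arcs which cross the diagram minimally.
Then the resulting link is hyperbolic.

\begin{Lem}\label{hyperbolic}
The interior of $X$ has a complete hyperbolic metric of finite volume, in which the metrics on $X_0$ and on the blocks do not depend on $n$.
\end{Lem}

\begin{proof}
One checkerboard graph of our diagram of $L^0$ is obtained from $\Gamma $ by deleting the leaves and doubling every edge.
It is $2$-connected, being a union of squares joined along edges.
Hence the diagram is reduced, and $L^0$ is prime and non-split by Menasco \cite{menasco}.
It has more than two components, so it is not a $2$-braid.
Each belt passes through two distinct regions of the same color, and its arc crosses the diagram twice.
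For a twist edge $uw$ these are the regions inside $L_u$ and $L_w$.
For a bar they are the two adjacent faces of $\Gamma $.
Each bounded face contains exactly one bar, and the bar of each ordinary site lies on a bounded face, so no pair is repeated.
Thus $X_1$ is hyperbolic.

The twice-punctured disks bounding the blocks can be taken to be disjoint and totally geodesic, and any homeomorphism between two of them is isotopic to an isometry \cite{adams1}.
So the blocks can be stacked by isometries.
\end{proof}

We identify $X$ with a compact core bounded by horospherical tori.
Choose these so that all level slopes have the same small length; they then match along the stacks.
Fix a horospherical collar of $\partial X$ in $X$ of width one.
Thurston's Dehn filling theorem, in the form of geometric convergence (\cite{thurston}, \cite[Chapter E]{benedetti}), gives the following once $N,N_\tau ,\ell $ are all large in terms of $n$.
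The manifold $M$ is hyperbolic, the inclusion $X\rightarrow M$ can be taken to be $2$-bilipschitz, and each attached solid torus together with the adjacent collar is a metric {\it tube} about a closed geodesic, its core.
We assume this from now on.
Areas of maps are counted with multiplicity.
We round corners of piecewise smooth maps without mention, as this changes areas arbitrarily little.

Define a map $\kappa :M\rightarrow M$ which is the identity outside the tubes and collapses each attached solid torus to its core.
In a tube of radius $\rho $ with boundary $T$, write the collar as $T\times [0,1]$, with $T\times \{1\}=T$.
Let $\kappa $ send $(w,s)$ to the point at distance $r$ from the core on the radial segment to $w$, where $\sinh r=s\sinh \rho $.
This map is homotopic to the identity by a homotopy supported in the tubes.

\begin{Lem}\label{area}
The maps $\kappa \sigma ^A_t$ and $\kappa \sigma ^B_t$ can be taken to have area at most a constant which depends only on $p$ and $q$.
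\end{Lem}

\begin{proof}
For the product metric on $T\times [0,1]$, the stretch factors of $\kappa $ are
$$\frac{\sinh \rho }{\cosh r},\qquad \frac{\sinh r}{\sinh \rho },\qquad \frac{\cosh r}{\cosh \rho }.$$
The product of any two is at most one.
Hence $\kappa $ multiplies areas in $X$ by at most a universal constant, and it annihilates areas in the attached solid tori.
So we need only bound the area of $\sigma ^A_t$ in the interior of $X$.

The sweep-out in the proof of Proposition \ref{splittings} meets $X_0$ in a compact family of surfaces independent of $n$ and of the fillings.
It crosses $W_v$ one block at a time, through a fixed family of slices $P\times \{t\}$, and the annulus joining a slice to $X_0$ lies in the solid torus of the belt.
At its start, we shrink $H^-_A$ first to a thin neighborhood of the union of $V^-$ and a fixed graph in $X_0$, and then to a spine.
We do the same at its end.
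The bound now follows from Lemma \ref{hyperbolic}, and the same applies to $B$.
\end{proof}

\section{Families of surfaces}\label{Families}

In Sections \ref{Families}--\ref{Separators} we suppose that $A$ and $B$ have a common stabilization $(\Sigma ,H^-,H^+)$ of genus $G=p+q-2$.
The isotopy may match $H^-_A$ with $H^+_B$.
In that case we exchange the names of $H^\pm _B$, reverse the sweep-out $\sigma ^B_t$, and let $M^B_t$ again be the side already swept.

Collapsing a ball which contains the trivial handles, we obtain a map $F_A:M\rightarrow M$ homotopic to the identity with $F_A(H^\pm )=H^\pm _A$.
Its restriction $\pi _A:\Sigma \rightarrow \Sigma _A$ pinches a subsurface to a point.
Define $F_B$ and $\pi _B$ similarly.

We recall some facts about maps $\Sigma \rightarrow M$ homotopic to the inclusion, all of which are onto on $\pi _1$.
For each metric on $\Sigma $ there is a unique harmonic map in this class, and it minimizes energy \cite{eells1,hartman}.
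It depends smoothly on the metric \cite{eells2}, and has area at most $4\pi (G-1)$ \cite[Theorem 3.2]{minsky}.
Energy is convex along geodesic homotopies \cite{hartman}.
With the normalization $\frac12\int |df|^2$, the energy of a map is at least its area.
The use of these facts below follows \cite[Section 5]{hass}.

\begin{Lem}\label{family}
There are a constant $C$, depending only on $p$ and $q$, and a continuous family of smooth maps $f_z:\Sigma \rightarrow M$, $z\in [0,1]^2$, of area at most $C$, such that:
\begin{enumerate}
\item $f_{(0,t)}=\kappa \sigma ^A_t\pi _A$ and $f_{(1,t)}=\kappa \sigma ^B_t\pi _B$.
\item On the bottom and top sides of the square, each $f_z$ factors through a graph, and the family sweeps out no volume.
\end{enumerate}
\end{Lem}

\begin{proof}
Define the left and right sides by (1).
The maps $f_{(0,0)}$ and $f_{(1,0)}$ extend to maps $g_0,g_1:H^-\rightarrow M$ which factor through graphs and are homotopic to the inclusion.
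Choose a homotopy $g_s$ between them and a deformation retraction $r_s$ of $H^-$ to a spine.
Define the bottom side by restricting to $\Sigma $ the three successive homotopies $g_0r_s$, $g_sr_1$ and $g_1r_{1-s}$.
Define the top side in the same way using $H^+$.
By Lemma \ref{area} the maps on the boundary have area at most a constant $C_0$.

For $z$ on the boundary, give $\Sigma $ the metric pulled back by $f_z$ plus a small multiple of a fixed metric.
Then $f_z$ has energy at most $C_0+1$.
Since $\pi _1(M)$ has trivial center, there is a unique geodesic homotopy from $f_z$ to the harmonic map for this metric, and it varies continuously with $z$.
All its maps have energy, and hence area, at most $C_0+1$.
Use these homotopies to fill a collar of the boundary of the square.
The space of metrics is convex, so our loop of metrics extends over the remaining disk.
Fill that disk with the corresponding harmonic maps.
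\end{proof}

Orient $\Sigma $ as $\partial H^-$.
For $y\notin f_z(\Sigma )$, let $d_z(y)\in \Z $ be the degree at $y$ of the $3$-chain swept out by the family along a path from $(0,0)$ to $z$.
It is independent of the path and locally constant in $(z,y)$.
The function $d_z$ is $0$ on the bottom side of the square and $1$ on the top side.
On the left and right sides it agrees, outside the tubes, with the characteristic functions of $M^A_t$ and $M^B_t$.

\section{Labeling the graph}\label{Labeling}

Fix a spine $K$ of $P\times \{\frac12\}\subset Q$ disjoint from the closed collar of $\partial X$.
Regard $Q$ as a subset of $\mathbb{R}^3$, and fix a small ball $\mathcal{B}$ about the origin such that the translates $K+b$, $b\in \mathcal{B}$, lie in the interior of $Q$ and keep a positive distance from the collar.
We use the same translates in every block.

\begin{Def}
A block is {\it quiet of degree} $d$ at $z$ if, for a set of $b$ of more than half the measure of $\mathcal{B}$, the graph $K+b$ misses $f_z(\Sigma )$ and $d_z=d$ on it.
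\end{Def}

\begin{Lem}\label{quiet}
Being quiet of degree $d$ is an open condition on $z$.
Moreover:
\begin{enumerate}
\item If $n$ is large in terms of $p$ and $q$, then for every $z$ any $n$ blocks include a quiet one.
\item There is a constant $D$, depending only on $p,q,n$, such that the degrees of two blocks quiet at the same $z$ differ by at most $D$.
\end{enumerate}
\end{Lem}

\begin{proof}
Openness follows by taking a compact set of suitable $b$ of more than half the measure.
Let $\alpha $ be the area of the part of $f_z$ in a given block.
The set of $b$ for which $K+b$ meets $f_z(\Sigma )$ is contained in the image of $f_z^{-1}(Q)\times K$ under $(x,k)\mapsto f_z(x)-k$.
Its measure is therefore at most a constant times $\alpha $.
The integer-valued function $d_z$ has total variation at most $\alpha $ in the block.
By the Poincar\'e inequality, with a median in place of the mean, there is an integer $d$ such that $\int _Q|d_z-d|$ is at most a constant times $\alpha $.
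These constants depend only on the fixed geometry of the blocks.
Hence there is $\delta >0$, depending only on $p$ and $q$, such that the block is quiet whenever $\alpha <\delta $.
This proves (1) for $n>C/\delta $.

The Poincar\'e inequality on $X$ bounds $\int _X|d_z-c|$, for some number $c$, in terms of $p,q,n$.
A quiet block of degree $d$ contains a definite volume on which $d_z=d$.
So $|d-c|$ is bounded, which proves (2).
\end{proof}

Fix $n$ as in (1).
The corner sites have no blocks, and we treat them differently.
For each corner, fix an open solid torus $U$ slightly larger than its tube and disjoint from all the graphs $K+b$.

\begin{Def}
A {\it push-off} of $f_z$ at a corner is a map which misses the core of $U$ and is obtained from $f_z$ by a homotopy that moves only a compact subset of $f_z^{-1}(U)$, and moves it within $U$.
Its {\it degree} is the value on the core of the degree function continued along this homotopy.
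\end{Def}

\begin{Lem}\label{pushoff}
Having a push-off of a given degree is an open condition on $z$.
If $\ell $ is large, then every $f_z$ has a push-off at each corner.
\end{Lem}

\begin{proof}
Given a push-off of $f_z$, choose a compact set in $f_z^{-1}(U)$ containing in its interior both the moved points and the preimage of the core.
If $z'$ is near $z$, a small homotopy in $U$ makes $f_{z'}$ agree with $f_z$ on this set and keeps all other points off the core.
Following it by the given homotopy proves openness.

By the coarea formula there is a horospherical torus $T$ in the collar, transverse to $f_z$, such that $f_z$ restricted to $f_z^{-1}(T)$ has length bounded independently of $\ell $ and $z$.
Let $V$ be the solid torus bounded by $T$, and let $F$ be a component of $f_z^{-1}(V)$.
The class of $f_z(\partial F)$ in $H_1(T)$ vanishes in $V$, so it is a multiple of $\mu +\ell \lambda $.
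For large $\ell $ the length bound forces it to be zero.
Thus $f_z|_{\partial F}$ extends to a map $F\rightarrow T$.
Up to homotopy relative to $\partial F$, the extensions into $T$ and into $V$ are permuted transitively by $H^1(F,\partial F;\pi _1T)$ and $H^1(F,\partial F;\pi _1V)$, respectively.
The first group surjects onto the second.
So $f_z|_F$ is homotopic in $V$, relative to $\partial F$, to a map into $T$.
Do this for every $F$.
\end{proof}

Divide each stack into three consecutive thirds, starting at $L_{s_v}$.
Assign the first third to the vertex $s_v$ and the last to $e_v$, with two exceptions.
The three thirds at the site $(1,2)$ are assigned, in order, to $e_{1,1},s_{1,2},e_{1,2}$.
Those at $(q,p-1)$ are assigned to $s_{q,p-1},e_{q,p-1},s_{q,p}$.
Every vertex other than a leaf now has its own $n$ blocks.

For such a vertex $u$, let $O^-_u$ be the set of $z$ at which one of its blocks is quiet of degree divisible by $\ell $.
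Let $O^+_u$ be the set at which one is quiet of degree not divisible by $\ell $.
For a leaf $u$, define $O^\pm _u$ in the same way from the degrees of push-offs at its corner.
By Lemmas \ref{quiet} and \ref{pushoff}, the two sets $O^\pm _u$ are open and cover the square.
Urysohn's lemma gives continuous functions $m_u:[0,1]^2\rightarrow \mathbb{R}$ with
\begin{equation}\label{signs}
m_u(z)\leq 0\ \Longrightarrow \ z\in O^-_u,\qquad m_u(z)\geq 0\ \Longrightarrow \ z\in O^+_u.
\end{equation}
We can also require $m_u<0$ and $m_u>0$ on any given disjoint closed subsets of $O^-_u$ and $O^+_u$, respectively.
The sign of $m_u(z)$ is the {\it label} of $u$ at $z$.

\begin{Def}
A path in $\Gamma $ is {\it vertical} if it joins the bottom of $R$ to the top, and {\it horizontal} if it joins the left side to the right.
It is {\it positive} at $z$ if $m_u(z)>0$ for all its vertices $u$, and {\it negative} if $m_u(z)<0$ for all of them.
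\end{Def}

\begin{Lem}\label{boundary}
The functions $m_u$ can be chosen so that:
\begin{enumerate}
\item All labels are negative on the bottom side of the square and positive on the top side.
\item At each point of the left side, some vertical path is positive or negative.
\item At each point of the right side, some horizontal path is positive or negative.
\end{enumerate}
\end{Lem}

\begin{proof}
On the bottom side every block is quiet of degree $0$.
Perturbing the map of the graph through which $f_z$ factors gives push-offs of degree $0$.
The same holds on the top side with degree $1$.

Along a sweep-out, a block is quiet of degree $0$ before it is reached and of degree $1$ after it is passed.
By \eqref{signs}, a label other than that of a leaf is negative before its stack is crossed and positive afterwards.
For $0<t<1$, deforming $\kappa $ to the identity in a corner tube gives a push-off.
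Its degree is $1$ if the core lies in the swept handlebody, and $0$ otherwise.
So we may require each leaf to be negative before, and positive after, a short interval at the appropriate end of the sweep-out, during which no stack is crossed.

The sites thus change their labels one at a time.
On the left side they do so in the lexicographic order of $(a,b)$.
The labels on the vertical paths $s_{a,1},e_{a,1},s_{a,2},\ldots ,e_{a,p}$ for $a=1$ and $a=q$ depend only on sites with first coordinate $1$ and $q$, respectively.
At any time, either the first path is positive or the second is negative.

On the right side the order is the lexicographic order of $(b,a)$ or its reverse.
Consider the horizontal paths $s_{1,b},e_{1,b},s_{2,b},\ldots ,e_{q,b}$ for $b=1$ and $b=p$.
The first depends on the sites up to $(1,2)$ in the lexicographic order, and the second on the sites from $(q,p-1)$ on.
Since $p\geq 3$, the site $(1,2)$ precedes $(q,p-1)$.
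So at any time one of these paths is positive or negative.
\end{proof}

\section{Separating the labels}\label{Separators}

\begin{Def}
A {\it separator} at $z$ is a set $S$ of vertices of $\Gamma $ which contains every $u$ with $m_u(z)=0$ and at least one end of every edge $uw$ with $m_u(z)m_w(z)<0$.
\end{Def}

The aim of this section is to find a separator with at most $G$ vertices at every $z$.
We first complete the choice of the fillings.
Write $\F =\Z /\ell \Z $.
Recall that the {\it matching number} $\nu $ of a graph is the largest number of pairwise disjoint edges in it.

\begin{Lem}\label{generic}
There are arbitrarily large integers $N_\tau $ such that the following holds for all large primes $\ell $.
Let $\mathcal{U}$ be a set of vertices other than leaves, and let $d_u$ $(u\in \mathcal{U})$ be integers differing by at most $D$.
Let $\Gamma '$ be the graph on $\mathcal{U}$ formed by the edges $uw$ of $\Gamma $ which are not bars and have $d_u\neq d_w$.
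Then the matrix
$$\Omega =\big((d_u-d_w)\lk (L_u,L_w)\big)_{u,w\in \mathcal{U}}$$
has rank at least $2\nu (\Gamma ')$ over $\F $.
\end{Lem}

\begin{proof}
Take a maximum matching.
Consider the minor of $\Omega $ whose rows are its vertices of type $e$ and whose columns are its vertices of type $s$.
Regard the linking numbers of the twist edges as independent variables.
The nonzero terms of the minor correspond to the perfect matchings of these vertices in $\Gamma '$.
The row and column edges form a disjoint union of paths, and a forest has at most one perfect matching.
So different terms use different sets of twist edges, and the minor is a nonzero integer polynomial.
Only finitely many polynomials arise, and they do not depend on the fillings.
Choose the $N_\tau $ so that none of them vanishes, and take $\ell $ larger than $D$ and than their absolute values.
The transposed minor is then also nonzero in $\F $.
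As $\Omega $ vanishes between vertices of the same type, its rank is at least $2\nu (\Gamma ')$.
\end{proof}

Fix $z$.
For each vertex $u$ other than a leaf, choose among its blocks a quiet one of degree $0$ in $\F $ if $m_u(z)\leq 0$, and a quiet one of nonzero degree in $\F $ if $m_u(z)\geq 0$.
This is possible by \eqref{signs}.
Two blocks are chosen when $m_u(z)=0$, and one otherwise.
A {\it jump} is a pair of consecutive chosen blocks in a stack whose degrees differ in $\F $.
Let $J$ be the number of jumps.

For an ordinary site $v$, let $d_{s_v}$ and $d_{e_v}$ be the degrees of the first and last chosen blocks in its stack.
Given a push-off at each corner, let $d_{e_{1,1}}$ and $d_{s_{q,p}}$ be their degrees.
We write $\xi \cdot \xi '$ for the cup product pairing on $H^1(\Sigma ;\F )$.

\begin{Lem}\label{cup}
There are classes $\xi _u\in H^1(\Sigma ;\F )$, one for each component $L_u$ of $L$, such that, up to one overall sign,
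\begin{equation}\label{pairing}
\xi _u\cdot \xi _w=(d_u-d_w)\lk (L_u,L_w).
\end{equation}
There is a nondegenerate subspace $Y$ of dimension $2J$ orthogonal to all of them.
Changing the push-off at a corner changes only the class of that corner component, and does not change $Y$.
\end{Lem}

\begin{proof}
In each chosen block take a translate of $K$ which misses $f_z(\Sigma )$ and has the degree of the block.
Let $\mathcal{K}$ be the union of these graphs and the two corner cores.
Performing both push-offs gives a map $f:\Sigma \rightarrow M\setminus \mathcal{K}$.
By the definition of degree,
$$f_*[\Sigma ]=\sum _{k}d(k)\,[\partial N(k)]\in H_2(M\setminus \mathcal{K}),$$
where $k$ runs over the components of $\mathcal{K}$, $d(k)$ is the degree on $k$, and $N(k)$ is a regular neighborhood.

In each $W_v$ choose a level $P\times \{t\}$ between every two consecutive chosen graphs.
These levels cut $W_v$ into handlebodies whose spines are the chosen graphs.
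Hence $M\setminus \mathcal{K}$ deformation retracts to the union of $E$ and these levels.
Extend the inclusion of $E$ in $S^3\setminus L$ by mapping each level onto a meridian disk of the arc joining $L_{s_v}$ to $L_{e_v}$.
This defines a map $g:M\setminus \mathcal{K}\rightarrow S^3\setminus L$.

Let $T_u$ be the torus around $L_u$.
For the first and last graphs in $W_v$, the map $g$ sends $[\partial N(k)]$ to $[T_{s_v}]$ and $[T_{e_v}]$, respectively.
For the graphs between them it sends this class to zero.
So $(gf)_*[\Sigma ]=\sum _ud_u[T_u]$.
Let $\xi _u$ be the pullback by $gf$ of the class $\lk (\,\cdot \,,L_u)$.
The product of the classes for $u\neq w$ evaluates to $\lk (L_u,L_w)$ on $T_u$, to its negative on $T_w$, and to zero on the other tori.
This proves \eqref{pairing}.

For each level, collapse everything outside its interior to a point.
This gives a map to the torus $P/\partial P$, whose composition with $f$ has degree equal, up to sign, to the difference of the degrees of the two neighboring graphs.
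At a jump, $H^1(P/\partial P;\F )$ therefore pulls back to a nondegenerate plane.
These planes are mutually orthogonal because they have disjoint supports.
They are orthogonal to every $\xi _u$ because $g$ maps each level into a disk.
Let $Y$ be their sum.

Finally, if $L_u$ is a corner component and $w\neq u$, then $\lk (\,\cdot \,,L_w)$ vanishes modulo $\ell $ on the filling slope $\mu +\ell \lambda $ of $L_u$.
So its pullback by $g$ extends over the core at that corner, as do the classes defining $Y$.
Their pullbacks to $\Sigma $ are therefore unchanged by homotopies in that tube.
\end{proof}

\begin{Prop}\label{separator}
At every $z$ there is a separator with at most $G$ vertices.
\end{Prop}

\begin{proof}
We build $S$ in three steps.
First, for each jump put in $S$ a vertex to which one of its two blocks is assigned.
This uses at most $J$ vertices, and includes all vertices with label zero other than leaves.

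Next consider the corner $(1,1)$, and write $e=e_{1,1}$ and $s=s_{1,2}$.
The only component linking $L_s$ is $L_e$.
If the leaf $s_{1,1}$ has nonzero label, use a push-off whose degree in $\F $ is zero for a negative label and nonzero for a positive one.
There are three cases.
\begin{enumerate}
\item The leaf has nonzero label and $d_e=d_s$ in $\F $.
We retain $\xi _e$ and add nothing to $S$.
\item The leaf has nonzero label and $d_e\neq d_s$ in $\F $.
We add $e$ to $S$, put $\eta =\xi _e$, and discard $e$ from the list of indices.
\item The leaf has label zero.
Then there are two push-offs whose degrees differ in $\F $, giving classes $\xi _e'$ and $\xi _e''$.
Equation \eqref{pairing} is affine in $d_e$, so an affine combination $\xi _e$ of these classes satisfies it with $d_e=d_s$.
We retain this $\xi _e$, put $\eta =\xi _e'-\xi _e''$, and add the leaf to $S$.
\end{enumerate}
If $e$ is retained, we may now take $d_e$ to be the integer $d_s$.
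Treat the other corner symmetrically, with $s_{q,p}$ and $e_{q,p-1}$ in place of $e$ and $s$.
By the last statement of Lemma \ref{cup}, the two corners do not interfere.
Let $J'\leq 2$ be the number of vertices added in this step, and let $\mathcal{U}$ be the set of indices which have not been discarded.

In every case $\xi _s$ is orthogonal to $Y$ and to all $\xi _u$ with $u\in \mathcal{U}$.
In cases (2) and (3) it pairs nontrivially with $\eta $, and it is orthogonal to any class $\eta $ coming from the other corner.
So adjoining each $\eta $ to the span of $Y$ and these $\xi _u$ raises the rank of the pairing by two.
All the $d_u$ with $u\in \mathcal{U}$ are now degrees of quiet blocks, so Lemmas \ref{quiet} and \ref{generic} apply.
We obtain
$$2G=\dim H^1(\Sigma ;\F )\geq 2J+2J'+\rank \Omega \geq 2J+2J'+2\nu (\Gamma ').$$
The graph $\Gamma '$ is bipartite.
By K\H{o}nig's theorem, some $\nu (\Gamma ')$ vertices meet all its edges.
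Add them to $S$ as the third step.
Then $|S|\leq G$, and $S$ contains all vertices with label zero.

It remains to check that an edge $uw$ with neither end in $S$ has equal labels at its ends.
Each end which is not a leaf has exactly one chosen block.
If the edge is an ordinary bar, or is $e_{1,1}s_{1,2}$ or $e_{q,p-1}s_{q,p}$, then these blocks are consecutive in one stack and do not form a jump.
If the edge is $s_{1,1}e_{1,1}$, we are in case (1), and the degree of the push-off agrees in $\F $ with $d_{s_{1,2}}$, the degree of the block chosen for $e_{1,1}$.
The other leaf is symmetric.
For any remaining edge, $d_u$ and $d_w$ are the degrees of the blocks chosen for $u$ and $w$, and they are equal because $uw$ is not in $\Gamma '$.
In each case the labels agree.
\end{proof}

\section{Paths in a rectangle}\label{Paths}

This section concerns only the graph $\Gamma $.
We begin with the shape of a small set which meets all vertical and horizontal paths.

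\begin{Lem}\label{tree}
Suppose a set $S$ of at most $p+q-2$ vertices meets every vertical and every horizontal path.
Then $S$ is the vertex set of a tree $\mathcal{T}$ with the following properties:
\begin{enumerate}
\item Each edge is a segment in one of the directions $(2,0)$, $(0,2)$, $(1,\pm 1)$, of exactly that size.
\item The projections of the edges to the two axes cover exactly $[2,2q-1]$ and $[2,2p-1]$, and on each axis no two of them overlap in an interval.
\end{enumerate}
In particular, $S$ is disjoint from $\partial R$.
\end{Lem}

\begin{proof}
To a vertex $(i,j)$ associate the closed diamond $|x-i|+|y-j|\leq 1$.
These diamonds cover $R$, and two of them share a side exactly when their vertices are adjacent.
Let $\Delta $ be the part of $R$ covered by the diamonds of $S$.
An arc in $R\setminus \Delta $ joining opposite sides of $R$ could be moved off the corners of the diamonds, and would give a vertical or horizontal path missing $S$.
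So there is no such arc.
Hence $\Delta $ contains an arc from left to right and an arc from bottom to top, and these meet.
Thus a component of $\Delta $ meets all four sides of $R$.

Two distinct diamonds meet exactly when their centers differ by a vector as in (1).
So some subset of $S$ is the vertex set of a tree satisfying (1) and having vertices with $i\leq 2$, with $i\geq 2q-1$, with $j\leq 2$ and with $j\geq 2p-1$.
The two projections of each edge have total length $2$.
The total length of all the projections is therefore at most $2(p+q-3)$.
It is also at least $(2q-3)+(2p-3)$, which is the same number.
Equality gives all the assertions.
\end{proof}

\begin{Lem}\label{winding}
Let $m_u:[0,1]^2\rightarrow \mathbb{R}$ be continuous functions with the three properties in Lemma \ref{boundary}.
Then there is a point $z$ at which every separator has at least $p+q-1$ vertices.
\end{Lem}

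\begin{proof}
Suppose that every $z$ has a separator with at most $p+q-2$ vertices.
Define continuous functions
$$v_\pm (z)=\max _{\gamma }\min _{u\in \gamma }\max \{\pm m_u(z),0\},$$
where $\gamma $ runs over the vertical paths.
Define $h_\pm $ in the same way with horizontal paths.
Every vertical path meets every horizontal path, so $v_+h_-=v_-h_+=0$.
Put
$$\Phi =(v_+-h_-,\ h_+-v_-):[0,1]^2\rightarrow \mathbb{R}^2.$$
Then $\Phi (z)=0$ exactly when no vertical or horizontal path is positive or negative at $z$.
Moreover $\Phi (z)$ is in the open fourth quadrant exactly when there are vertical paths of both signs, and in the open second quadrant exactly when there are horizontal paths of both signs.

The bottom and top sides of the square map into the open third and first quadrants.
The image of the left side avoids the closed second quadrant, and that of the right side avoids the closed fourth quadrant.
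Hence the boundary has winding number $\pm 1$ about the origin.

Let $Z=\Phi ^{-1}(0)$.
For $z\in Z$, take a separator $S$ with $|S|\leq p+q-2$.
The label is constant and nonzero on each component of $\Gamma \setminus S$, so Lemma \ref{tree} applies to $S$.
In particular, all vertices on $\partial R$ have nonzero labels.
Thus $Z$ is a finite disjoint union of compact sets $Z_\beta $, indexed by the labelings $\beta $ of these vertices.
We claim that for each $\beta $, one of the following holds throughout a neighborhood of $Z_\beta $:
\begin{itemize}
\item there are not vertical paths of both signs;
\item there are not horizontal paths of both signs.
\end{itemize}
Given the claim, $\Phi $ omits an open quadrant near each $Z_\beta $, so its local degree there is zero.
This contradicts the winding number.

To prove the claim, count the sign changes of $\beta $ along each side of $R$.
If the top or the bottom has none, the first alternative holds.
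If the left or the right side has none, the second holds.

Suppose each side has exactly one.
The vertices $(1,2p-1)$ and $(2,2p)$ are adjacent and lie outside $S$, so they have the same label.
Hence the leftmost labels on the bottom and the top are opposite, and the two signs occur in opposite orders along these sides.
Vertical paths of opposite signs would have to cross, so the first alternative holds.

Otherwise some side has at least two changes.
The claim and Lemma \ref{tree} are invariant under the half-turn and the exchange of coordinates, so we may assume that this side is the bottom.
Say the sign changes between $(2a-1,1)$ and $(2a+1,1)$, and again between $(2c-1,1)$ and $(2c+1,1)$, where $a<c<q$.
Take any $z\in Z_\beta $, with its separator $S$ and tree $\mathcal{T}$.
Then $(2a,2)$ and $(2c,2)$ belong to $S$.
By Lemma \ref{tree}(2), the path between them in $\mathcal{T}$ runs straight along the line $j=2$.
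Delete its last edge, from $(2c-2,2)$ to $(2c,2)$.
The two remaining subtrees lie in $i\leq 2c-2$ and in $i\geq 2c$.
The second contains a vertex with $i=2q-1$, and by parity that vertex has $j\geq 3$.
So the vertical projection of the second subtree covers $[2,3]$.
It follows that the first subtree lies in the line $j=2$.

The vertices with $i<2c$ and $j\geq 3$ therefore span a connected subgraph disjoint from $S$.
They have one common nonzero label at $z$, and hence at all nearby points.
At such a point, a horizontal path of the opposite sign must remain in $j\leq 2$ until it first reaches $i=2c$.
It must then pass through both $(2a-1,1)$ and $(2a+1,1)$, which have different labels.
This is impossible, so the second alternative holds.
\end{proof}

\section{The main theorem}\label{Main}

Theorem \ref{main} follows from the next statement, which records the order of our choices.

\begin{Thm}
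Let $p\geq q\geq 2$ and $p\geq 3$.
Choose $n$ as in Lemma \ref{quiet}, then sufficiently large integers $N$ and $N_\tau $ with the $N_\tau $ as in Lemma \ref{generic}, and finally a sufficiently large prime $\ell $.
Then the manifold $M$ of Section \ref{Splittings} is hyperbolic, and its Heegaard splittings $A$ and $B$, of genera $p$ and $q$, have stable genus $p+q-1$.
\end{Thm}

\begin{proof}
The area bound $C$ depends only on $p$ and $q$, and the constant $D$ depends only on $p,q,n$.
So the choices can be made in the stated order, before any common stabilization is considered.
By Section \ref{Area} the manifold $M$ is hyperbolic.
By Propositions \ref{splittings} and \ref{upper}, the splittings have genera $p$ and $q$ and stable genus at most $p+q-1$.

Suppose the stable genus is smaller.
After further stabilizing if necessary, there is a common stabilization of genus $G=p+q-2$, for one of the two ways of matching the handlebodies.
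In either case, Lemmas \ref{family} and \ref{boundary} give functions $m_u$ on the square to which Lemma \ref{winding} applies.
At some point every separator therefore has at least $p+q-1$ vertices.
Proposition \ref{separator} gives a separator at that point with at most $p+q-2$ vertices, a contradiction.
\end{proof}

\end{document}
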